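\documentclass{amsart}
\usepackage[letterpaper,hmarginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\B}{\mathsf{B}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{example}[thm]{Example}

\title{Return to Equilibrium for the Toda Lattice With an Impurity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the infinite Toda lattice at positive temperature, with its integrability broken by an impurity. The impurity is a potential of polynomial growth that acts on finitely many lattice particles, and may couple them to finitely many further particles of any masses. The dynamics are deterministic, and no parameter is assumed small. We show that (i) the zero entropy factor of these dynamics can involve only the internal state of the added particles; (ii) under a bracket condition, which is vacuous if no particles are added, they form a Kolmogorov flow; and (iii) they then return to thermal equilibrium from every absolutely continuous initial law. The proof constructs wave operators for very fast quasiparticles, and shows that such a quasiparticle shifts the thermal background by one site as it crosses the impurity.
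\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{Toda lattice} is the chain of unit masses, with positions $(q_j)_{j\in\Z}$ and momenta $(p_j)_{j\in\Z}$, in which neighbors interact through the potential $e^{q_j-q_{j+1}}$. It is completely integrable: the spectrum of its tridiagonal Lax matrix is conserved \cite{Fla,Mos}. At thermal equilibrium it behaves as a dense gas of quasiparticles, one for each eigenvalue. Aggarwal \cite{Agg} defined the locations of these quasiparticles and proved the scattering relation that governs them. At sufficiently low density, this has since led to their effective velocities \cite{Agg2} and, in works of Aggarwal--Nicoletti, to their fluctuations \cite{AN1} and to the generalized hydrodynamic limit \cite{AN2}.

These results use exact integrability, which no physical chain has. What happens when it is broken is among the main open questions in the subject; see \cite[Section IV.C]{DGMSV} and \cite[Section 1]{AN2}. One basic way to break it is through a local \emph{impurity}, as has been studied in the physics literature \cite{Bas,DDB,Hub}. Here this means passing to the Hamiltonian
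\begin{equation}\label{ham}
\mathfrak H=\sum_{j\in\Z}\Big(\frac{p_j^2}{2}+e^{q_j-q_{j+1}}\Big)+\sum_{i=1}^d\frac{m_iv_i^2}{2}+U(q_{-k},\ldots,q_k;Q_1,\ldots,Q_d),
\end{equation}
where $(Q_i,v_i)$ are the positions and velocities of $d\ge0$ further particles. The Lax spectrum is no longer conserved, and the motion near the impurity can be as complicated as that of a general mechanical system. One then asks whether the dynamics are ergodic and relax to equilibrium, or whether energy can stay trapped at the impurity, for example in a nonlinear localized mode.

This is an instance of the classical problem of \emph{return to equilibrium}. Strong ergodic properties are known for the harmonic crystal \cite{LL} and for hard rods \cite{Sin,AGL}. They are also known for a particle in contact with an ideal gas, by works of Goldstein--Lebowitz--Ravishankar \cite{GLR} and Boldrighini--Pellegrinotti--Presutti--Sinai--Soloveichik \cite{BPPSS}. Closest to our setting is the theorem of Jak\v{s}i\'c--Pillet \cite{JP}, who proved mixing for finite Hamiltonian systems coupled to a harmonic field; see also Eckmann--Pillet--Rey-Bellet \cite{EPR}. In \cite{GLR,BPPSS,JP,EPR} the reservoir is free. Its effect on the system is therefore given by a Poisson stream of collisions or by a Gaussian Langevin equation. Neither reduction is available for an anharmonic reservoir.

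In this paper we solve the problem when the reservoir is the Toda lattice. At every temperature and pressure, and for $U$ of any strength, we prove that \eqref{ham} generates a \emph{Kolmogorov flow} under its Gibbs measure, provided that no part of the added system decouples from the lattice (Theorem \ref{main2}). In particular it is ergodic and mixing of all orders. The case $U=0$ is included, but the content of the theorem is that $U$ is arbitrary. It applies, for instance, to a Fermi--Pasta--Ulam--Tsingou (FPUT) chain of any length and any masses attached to the lattice.

We make no attempt to describe how a typical quasiparticle scatters off the impurity. We use only quasiparticles of spectral parameter $\lambda\approx\Lambda\gg1$. Their density is roughly $e^{-\Lambda^2/2}$, so they are very rare, but in infinite time infinitely many of them arrive. The proof has three steps.

1. \emph{A finite rate of instability}: We first bound the rate at which the dynamics can amplify a disturbance. Comparison estimates of Lieb--Robinson type, such as those in \cite[Section 4]{Agg}, give a rate that diverges with the time horizon, since the lattice contains arbitrarily hot regions. However, suitable sums of displacements in the open Toda lattice are concave functions of the initial data. This implies that disturbances grow only polynomially away from the impurity, and a multiscale argument then gives a finite exponential rate for \eqref{ham} (Proposition \ref{stable}).

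2. \emph{Wave operators}: The tail of a receding quasiparticle acts on the impurity with a force of order $e^{-\lambda t}$. For large $\lambda$ this decay beats the rate from the first step. So, to a typical state $x$ we can associate a state $z$ that has one more outgoing quasiparticle and the same distant future near the impurity. Because the half-line spectral measure is a Gamma process \cite{NTT}, this can be done in an almost measure preserving way (Proposition \ref{wave}). As in Hopf's argument for geodesic flows \cite{Hop}, any function $g$ in the zero entropy factor then satisfies $g(z)=g(x)$. The same holds for incoming quasiparticles.

3. \emph{Crossing the impurity}: A fast quasiparticle crosses the impurity in time $O(\Lambda^{-1}\log\Lambda)$, which is too short for $U$ to act. As in Newton's cradle, each lattice particle it passes takes over the state of its neighbor, displaced by the scattering shift $2\log\Lambda$. Adding the quasiparticle on one side and removing it on the other therefore shifts the lattice relative to the impurity (Proposition \ref{cross}). Thus $g$ is invariant under the spatial shift, which is ergodic, and so $g$ does not depend on the lattice.

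We close by noting what is not proven. We obtain no rate of mixing, and we do not treat reservoirs at two different temperatures. The third step requires that the lattice particles keep their unit masses and their exponential repulsion, so it does not cover a change of mass within the Toda chain itself. Finally, a perturbation of every bond should eventually stop any quasiparticle, and our method says nothing about ergodicity in that case.

\section{Results}\label{Results}

\subsection{Toda Lattice With an Impurity}

Fix integers $k\ge1$ and $d\ge0$, and masses $m_1,\ldots,m_d>0$. We take $U$ in \eqref{ham} to be invariant under a simultaneous translation of all its arguments. We allow $m_1=\infty$, in which case $v_1=0$ is omitted from the variables. The particle $Q_1$ is then a fixed anchor, so pinning potentials are included. Set
\[
r_j=q_{j+1}-q_j;\qquad a_j=e^{-r_j/2};\qquad \xi_i=Q_i-q_0;\qquad F_j=-\partial_{q_j}U .
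\]
A state is a point $x=(r,p,\xi,v)$, and the state space $\mathcal X$ carries the product topology. The equations of motion are
\begin{equation}\label{eom}
\dot r_j=p_{j+1}-p_j;\qquad \dot p_j=a_{j-1}^2-a_j^2+F_j;\qquad \dot\xi_i=v_i-p_0;\qquad \dot v_i=-m_i^{-1}\partial_{Q_i}U .
\end{equation}
A trajectory is \emph{tempered} if on each compact time interval it satisfies $|p_j|+a_j\le C(1+|j|)^{1/4}$, for some $C$. For an interval $I\subseteq\Z$, the \emph{Lax matrix} $\bm L_I(x)$ is the symmetric tridiagonal matrix indexed by $I$ with entries $L_{jj}=p_j$ and $L_{j,j+1}=a_j$.

\subsection{Thermal Equilibrium}

Fix $\beta,\theta>0$. Let $\mu_0$ be the thermal equilibrium of the unperturbed lattice. Under it the $p_j$ and $a_j$ are independent, with densities proportional to $e^{-\beta p^2/2}$ and $a^{2\theta-1}e^{-\beta a^2}$. Let $\m$ be the product of $\mu_0$, Lebesgue measure in $\xi$, and the centered Gaussian laws of variance $(\beta m_i)^{-1}$ for the $v_i$. The following is assumed throughout.

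\begin{assumption}\label{assume}
The function $U$ is smooth and bounded below. It and each of its derivatives grow at most polynomially in $(\xi,r_{-k},\ldots,r_{k-1})$. For some $c>0$, we have $\int e^{c|\xi|-\beta U}d\m<\infty$.
\end{assumption}

Adding a constant to $U$, we may assume that the \emph{Gibbs measure} $\mu=e^{-\beta U}\m$ is a probability measure. For $N\ge k$, let $\Phi^N_t$ be the flow of the finite system formed by the added particles and the lattice particles $|j|\le N$, at pressure $\theta/\beta$. That is, $a_N^2$ and $a_{-N-1}^2$ are replaced by $\theta/\beta$ in \eqref{eom}, and the remaining variables are frozen. The next proposition is of a standard type \cite{LLL}, and is proven in Appendix \ref{App}.

\begin{prop}\label{flow}
For $\mu$-almost every $x$, there is a unique tempered solution $(\Phi_tx)_{t\in\R}$ of \eqref{eom} with initial state $x$. It is the limit of $\Phi^N_tx$, locally uniformly in $t$. The flow $\Phi$ preserves $\mu$.
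\end{prop}

\subsection{The Kolmogorov Property}

The \emph{Pinsker $\sigma$-algebra} $\Pi$ is the largest factor of $(\mathcal X,\mu,\Phi_1)$ of zero entropy. All conserved quantities and all eigenfunctions of the flow are $\Pi$-measurable. We call $\Phi$ a \emph{Kolmogorov flow} if $\Pi$ is trivial. Our first result needs no condition beyond Assumption \ref{assume}.

\begin{thm}\label{main1}
Every $\Pi$-measurable function is almost surely a function of only the relative positions $(Q_i-Q_1)$ and the velocities $(v_i)$ of the added particles.
\end{thm}

These variables cannot be removed in general. If two equal masses are tied to $q_0$ by equal harmonic springs, then $Q_1-Q_2$ oscillates freely forever. We exclude such decoupling by the usual rank condition from control theory \cite{SJ}.

\begin{definition}[Bracket condition]
For frozen lattice positions $q=(q_{-k},\ldots,q_k)$, consider the vector field
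\[
Y_q=\sum_{i:m_i<\infty}\big(v_i\partial_{Q_i}-m_i^{-1}\partial_{Q_i}U(q;Q)\,\partial_{v_i}\big)
\]
on the phase space of the added particles of finite mass (the anchor, if present, is placed at $0$). Let $\mathfrak g$ be the smallest Lie algebra of vector fields that contains every $Y_q-Y_{q'}$, and is closed under multiplication by smooth functions and under brackets with every $Y_q$. The \emph{bracket condition} holds if $\mathfrak g$ spans the tangent space at each point of a connected open set of full measure.
\end{definition}

\begin{thm}[Kolmogorov property]\label{main2}
If the bracket condition holds, then $(\mathcal X,\mu,\Phi)$ is a Kolmogorov flow. In particular, it is ergodic and mixing of all orders.
\end{thm}

\begin{example}
The condition is vacuous if there are no added particles of finite mass. So the theorem applies if finitely many bond potentials $e^{-r}$ are replaced by $e^{-r}+V_j(r)$, for any smooth $V_j$ that are bounded below and have polynomially bounded derivatives. On any given bounded set, these bond potentials can be prescribed at will. It also applies if finitely many particles are pinned by confining polynomial potentials.
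\end{example}

\begin{example}
Let $U=\sum_{i=0}^{d}V_i(Q_{i+1}-Q_i)$, where $Q_0=q_0$, $Q_{d+1}=q_1$, and the $V_i$ are nonconstant polynomials that are bounded below. This is an FPUT chain with arbitrary masses, placed between two Toda leads. The ends of the leads still repel each other through $e^{q_0-q_1}$; by translating one lead, this term can be given any positive coefficient, however small.

The bracket condition holds here. A finite difference of $Y_q$ in $q_0$, of order $\deg V_0-1$, is a nonzero multiple of $\partial_{v_1}$. Next, $[\partial_{v_i},Y_q]=\partial_{Q_i}$. Finally, bracketing $Y_q$ with $\partial_{Q_i}$ a total of $\deg V_i-1$ times gives a nonzero multiple of $\partial_{v_{i+1}}$, modulo $\partial_{v_{i-1}}$ and $\partial_{v_i}$.
\end{example}

The first part of the following corollary applies, for instance, if the lattice starts in its own equilibrium $\mu_0$ and $(\xi,v)$ has an arbitrary density. In the second part, time is sent to infinity before the volume.

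\begin{cor}[Return to equilibrium]\label{return}
Assume the bracket condition.
\begin{enumerate}
\item If $\mu'\ll\mu$ is a probability measure and $f$ is bounded and measurable, then $\int f\circ\Phi_t\,d\mu'\to\int f\,d\mu$ as $|t|\to\infty$.
\item If $f$ is bounded and continuous, then $\lim_{T\to\infty}T^{-1}\int_0^Tf\circ\Phi^N_t\,dt$ converges in $L^2(\mu)$ to $\int f\,d\mu$, as $N\to\infty$.
\end{enumerate}
\end{cor}

\subsection{Notation}

Replacing $(q_j,t,U)$ by $(q_j-j\log\beta,\beta^{-1/2}t,\beta U)$, we assume from now on that $\beta=1$. Constants $c,C>0$ may depend on the model and may change between lines. We write $\|x-y\|$ for the supremum of the absolute differences of all coordinates $(r,p,\xi,v)$.

Let $\Theta$ be the map that replaces each $(q_j,p_j)$ by $(q_{j+1},p_{j+1})$, and let $S_D$ replace each $q_j$ by $q_j+D$. Both leave $(Q,v)$ unchanged. These maps of $\mathcal X$ commute and preserve $\m$.

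\subsection{Outline}

Section \ref{Prelim} collects preliminary facts; those that are not quoted are proven in Appendix \ref{App}. Section \ref{Compare} bounds the rate of instability. Section \ref{Block} gives coordinates for a Lax matrix with one large eigenvalue. Section \ref{Wave} constructs the wave operators, and Section \ref{Proof} proves the results above.

\section{Miscellaneous Preliminaries}\label{Prelim}

\subsection{Bounds on the Dynamics}

The first lemma follows by iterating its hypothesis $m$ times, as in \cite[Section 4.1]{Agg}. We also use it with time reversed.

\begin{lem}\label{LR}
Let $\delta_j:[0,\tau]\to[0,A]$ be continuous for $|j-i|\le m$. Suppose that $\delta_j(t)\le M\int_0^t\max_{|j'-j|\le1}\delta_{j'}(s)\,ds$ whenever $|j-i|<m$. Then $\delta_i\le A(eM\tau/m)^m$.
\end{lem}

Writing the coordinates of $\Phi_tx$ as functions of $t$, define
\begin{equation}\label{K}
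K(x)=\sup_{t\in\R}\sup_{j\in\Z}\frac{1+|p_j(t)|+a_j(t)+|r_j(t)|+|\xi(t)|+|v(t)|}{(1+|j|+|t|)^{1/4}} .
\end{equation}
Observe that $1\le K(\Phi_sx)\le(1+|s|)^{1/4}K(x)$. In particular, $K$ is continuous along trajectories.

\begin{lem}\label{Ktail}
We have $\mu(K>A)\le Ce^{-A^c}$ for all $A\ge1$.
\end{lem}

\subsection{Spectral Measures}

Consider a half-line configuration $(a_0,p_1,a_1,p_2,\ldots)$, either finite or with $a_j=O(j^{1/4})$. Let $\gamma$ be $a_0^2$ times the spectral measure of $\bm L_{[1,\infty)}$ at the site $1$, and let $P_0,P_1,\ldots$ be its orthonormal polynomials. The first $m$ moments of $\gamma$ (starting from its mass) and the first $m$ entries of the configuration are smooth functions of each other. The least squared norm in $L^2(\gamma)$ of a monic polynomial of degree $j-1$ is $a_0^2\cdots a_{j-1}^2$. Hence,
\begin{equation}\label{hankel}
\det\Big[\int E^{i+j}\gamma(dE)\Big]_{0\le i,j<m}=\exp\Big(\sum_{j=1}^m(q_0-q_j)\Big).
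\end{equation}
For the normalized spectral measure, this holds with $q_1$ in place of $q_0$.

A \emph{Jacobi matrix} is a symmetric tridiagonal matrix with positive off-diagonal entries; we use $(r,p)$ as coordinates for it.

\begin{lem}[\cite{Tho,DE,Mos}]\label{classical}
Let an $m\times m$ Jacobi matrix have eigenvalues $\lambda_1>\cdots>\lambda_m$. Let $w_i$ and $w_i'$ be the squares of the first and last entries of its unit eigenvectors.
\begin{enumerate}
\item We have $w_iw_i'=\prod_ja_j^2\cdot\prod_{j\ne i}(\lambda_i-\lambda_j)^{-2}$.
\item We have $\prod dr_j\prod dp_j=\prod_id\lambda_i\prod_{i<m}d\log(w_i/w_m)$.
\item Under the open Toda flow (free ends and no impurity), the $\lambda_i$ are constant and the $w_i(t)$ are proportional to $e^{-\lambda_it}w_i(0)$.
\end{enumerate}
\end{lem}

The next lemma is a form of the double commutation method of Gesztesy--Teschl \cite{GT}.

\begin{lem}\label{atom}
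Let $(q,p)$ and $(q',p')$ be infinite half-line configurations with $q_0'=q_0$ and $\gamma'=\gamma+w\delta_\lambda$, for some $w\in\R$. Set $u_j=P_{j-1}(\lambda)$ and $c_m=1+w\sum_{j=1}^mu_j^2$. Then, for $m\ge1$,
\[
\sum_{j=1}^m(q_j-q_j')=\log c_m;\qquad \sum_{j=1}^m(p_j'-p_j)=\frac{w\,a_mu_mu_{m+1}}{c_m}.
\]
\end{lem}

Under $\mu_0$, Nakano--Trinh--Trinh \cite{NTT} showed that $a_0^{-2}\gamma$ is a Dirichlet process with parameter $\theta$. Its mean was computed by Duy--Shirai \cite{DS}, and has density
\[
\rho(\lambda)=\frac{\Gamma(\theta)e^{-\lambda^2/2}}{\theta\sqrt{2\pi}}\,\Big|\int_0^\infty t^{\theta-1}e^{-t^2/2+\mathrm i\lambda t}dt\Big|^{-2}.
\]
The modulus of this integral is asymptotic to $\Gamma(\theta)\lambda^{-\theta}$ as $\lambda\to\infty$. Thus,
\begin{equation}\label{rho}
\theta\rho(\lambda)=(1+o(1))\,c_\theta\lambda^{2\theta}e^{-\lambda^2/2},\qquad\text{where}\quad c_\theta=(2\pi)^{-1/2}\Gamma(\theta)^{-1}.
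\end{equation}
Since $a_0^2$ is an independent Gamma variable of shape $\theta$, their result can be stated as follows.

\begin{lem}[\cite{NTT,DS}]\label{gamma}
Under $\mu_0$, we have $\gamma=\sum_iw_i\delta_{\lambda_i}$, where $\{(\lambda_i,w_i)\}$ is a Poisson process of intensity $\theta\rho(\lambda)d\lambda\cdot w^{-1}e^{-w}dw$. In particular, $\mathbb E[e^{-\int fd\gamma}]=\exp(-\theta\int\log(1+f)\rho\,d\lambda)$ for $f\ge0$.
\end{lem}

\subsection{Solutions of the Lax Pair}

Consider a tempered trajectory in which the particles $j\ge1$ obey the Toda equations; the particle $0$ may feel other forces. Fix $\lambda\in\R$. A \emph{Lax solution} is a nonzero sequence $(\phi_j(t))_{j\ge0}$ such that $a_{j-1}\phi_{j-1}+p_j\phi_j+a_j\phi_{j+1}=\lambda\phi_j$ for $j\ge1$, and
\begin{equation}\label{lax}
\partial_t\begin{bmatrix}\phi_j\\ \phi_{j+1}\end{bmatrix}=\bm A_j\begin{bmatrix}\phi_j\\ \phi_{j+1}\end{bmatrix}\quad\text{for $j\ge0$},\qquad\text{where}\quad \bm A_j=\begin{bmatrix}\frac12(\lambda-p_j)&-a_j\\ a_j&-\frac12(\lambda-p_{j+1})\end{bmatrix}.
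\end{equation}

\begin{lem}\label{laxlem}
Any nonzero value of $(\phi_0,\phi_1)$ at one time extends to a unique Lax solution. If it lies in $\ell^2$ at one time, then it does at all times. For each $\lambda$ there is at most one such solution, up to scaling. Any two $\ell^2$ Lax solutions, possibly with different $\lambda$, satisfy
\begin{equation}\label{flux}
\partial_t\sum_{i>j}\phi_i\psi_i=\frac{a_j}{2}(\phi_j\psi_{j+1}+\phi_{j+1}\psi_j),\qquad\text{for $j\ge0$}.
\end{equation}
\end{lem}

An $\ell^2$ Lax solution allows us to remove a quasiparticle from the trajectory.

\begin{lem}\label{remove}
Let $\phi$ be an $\ell^2$ Lax solution, and set $\dd_j=\sum_{i>j}\phi_i^2$ and $J_j=a_j\phi_j\phi_{j+1}$. Leave all particles unchanged except for those with $j\ge1$, for which we set
\begin{equation}\label{tilde}
\tilde q_j=q_j+\log\frac{\dd_{j-1}}{\dd_j};\qquad \tilde p_j=p_j+\frac{J_{j-1}}{\dd_{j-1}}-\frac{J_j}{\dd_j}.
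\end{equation}
The new trajectory is tempered. It obeys the same equations as the old one, except for additional forces on the particles $0$ and $1$, each of size at most $a_0^2(\phi_0^2+\phi_1^2)/\dd_0$.
\end{lem}

\subsection{The Pinsker \texorpdfstring{$\sigma$}{sigma}-Algebra}

We use the following facts from the theory of Rokhlin--Sinai \cite{RS}; see \cite[Chapter 18]{Gla}. The maps $\Phi_1$ and $\Phi_{-1}$ have the same Pinsker $\sigma$-algebra, and each $\Phi_t$ preserves it. If it is trivial, then the flow is mixing of all orders. If $\mathcal P_1,\mathcal P_2,\ldots$ are increasing finite partitions that generate the full $\sigma$-algebra, then modulo null sets
\begin{equation}\label{tail}
\Pi=\bigvee_{l\ge1}\bigcap_{m\ge1}\bigvee_{i\ge m}\Phi_{-i}\mathcal P_l .
\end{equation}
Let $\mathsf o(x)=(\xi,v,p_{-k},\ldots,p_k,r_{-k},\ldots,r_{k-1})$ denote the state of the impurity.

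\begin{lem}\label{hopf}
Let $\pi$ be a finite measure on pairs $(x,z)$, whose marginals are absolutely continuous with respect to $\mu$. Suppose that $\pi$-almost everywhere we have $|\mathsf o(\Phi_tx)-\mathsf o(\Phi_tz)|\le e^{-t}$ for all rational $t\ge0$. Then each $\Pi$-measurable function $g$ satisfies $g(x)=g(z)$, $\pi$-almost everywhere.
\end{lem}

\section{Comparison Estimates}\label{Compare}

The next proposition bounds the effect of an exponentially small force near the impurity. We state it backward in time, which is how it will be used.

\begin{prop}\label{stable}
For any sufficiently large constant $C_0$, the following holds with $\Xi=C_0K^{C_0}$. Let $x(t)=\Phi_tx$, where $K(x)<\infty$. Fix $\mathfrak c\ge0$, $\delta\in(0,1/4]$, and $0\le t_0\le T$, and set
\[
\omega(t)=\exp\Big(-\mathfrak ct-\int_0^t\Xi(x(s))\,ds\Big).
\]
Let $y$ be a tempered solution of \eqref{eom} on $[t_0,\infty)$, with additional forces of size at most $\delta\omega(t)$ on the particles $|j|\le k+1$. If $y=x$ on $[T,\infty)$, then $\|y(t)-x(t)\|\le2\delta\omega(t)$ for all $t\ge t_0$.
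\end{prop}

Integrability enters its proof through the following lemma.

\begin{lem}\label{convex}
Let $x(t)$ and $y(t)$ solve the open Toda lattice with $m$ particles. Suppose that $\|x(0)-y(0)\|\le1$, and that $x(0)$ satisfies $|p_j|+a_j\le A$ for all $j$, where $A\ge1$. Then, for all $t\in\R$,
\[
\|x(t)-y(t)\|\le CmA^3(1+|t|)^2\,\|x(0)-y(0)\|.
\]
\end{lem}

\begin{proof}
Let $\bm L$ be the initial Lax matrix of a solution. By Lemma \ref{classical}(3), we have $p_1(t)=-\partial_t\log[e^{-t\bm L}]_{11}$. Together with \eqref{hankel}, this gives
\[
\sum_{j=1}^l\big(q_j(0)-q_j(t)\big)=\log\tau_l,\qquad\text{where}\quad\tau_l=\det\big[(e^{-t\bm L})_{ij}\big]_{1\le i,j\le l}.
\]
Now $\tau_l$ is a diagonal entry of $e^{-t\bm L^{(l)}}$, where $\bm L^{(l)}$ is the action of $\bm L$ as a derivation on the $l$-th exterior power. Each diagonal entry of $\bm L^{(l)}$ is a sum of $p_j$, and each nonzero off-diagonal entry is some $a_j$. Expand $\tau_l$ in a Dyson series in the off-diagonal part. Each closed path has an even number of steps, so $\tau_l$ is a positive mixture of exponentials of linear functions of the initial data $(r,p)$. Thus $\log\tau_l$ is convex in $(r,p)$.

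On the ball of radius $2$ around $x(0)$, we have $|\log\tau_l|\le m|t|\,\|\bm L\|\le CmA|t|$. By convexity, $\log\tau_l$ is $CmA|t|$-Lipschitz on the ball of radius $1$. Taking second differences in $l$ bounds the differences of the $r_j(t)$. Isospectrality gives $a_j\le CA$ at all times, so integrating the equation for $\dot p_j$ bounds those of the $p_j(t)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stable}]
Let $\Delta=y-x$, and write $\Delta_j$ for its $(r_j,p_j)$ component. By temperedness and Lemma \ref{LR}, we have $\Delta_j\to0$ as $|j|\to\infty$, uniformly on $[t_0,T]$. So $\|\Delta(t)\|$ is continuous. Since the claimed bound is at most $1/2$, a continuity argument allows us to assume that $\|\Delta\|\le1$ on $[t_0,\infty)$. Let $X=\sup_{t\ge t_0}\|\Delta(t)\|/\omega(t)$, which is finite. It suffices to show that $X\le X/2+\delta$.

Fix $t\ge t_0$. Write $K=K(x(t))$ and $\eta=\sup_{s\ge t}\|\Delta(s)\|$, so that $\eta\le X\omega(t)$. Let $C_1$ be a large constant, chosen independently of $C_0$.

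First consider a site $i$ with $|i|\ge C_1K^8$, and set $\tau=|i|^{1/4}$. The sites $|j-i|\le|i|/2$ feel neither $U$ nor the additional forces. Let $x^0$ and $y^0$ solve the open Toda lattice on these sites and agree with $x$ and $y$ at time $t+\tau$. Set $\Delta^0=y^0-x^0$. On $[t,t+\tau]$, all four trajectories satisfy $|p_j|+a_j\le A$ at these sites, where $A=CK|i|^{1/4}$. By Lemma \ref{convex}, on this time interval,
\begin{equation}\label{delta0}
\|\Delta^0\|\le|i|^C\,\|\Delta(t+\tau)\| .
\end{equation}
To compare $\Delta$ with $\Delta^0$, set $\delta_j=|\Delta_j-\Delta^0_j|+\eta|x_j-x_j^0|$. These functions vanish at time $t+\tau$ and are at most $|i|^C\eta$. For the $r$ components, we have the identity
\[
(e^{-r-\Delta}-e^{-r})-(e^{-r^0-\Delta^0}-e^{-r^0})=(e^{-r}-e^{-r^0})(e^{-\Delta}-1)+(e^{-r^0-\Delta}-e^{-r^0-\Delta^0}),
\]
whose right side is at most $CA^2\delta_j$ in absolute value. So Lemma \ref{LR} applies, with $M=CA^2$ and $m=\lfloor|i|/4\rfloor$. As $eM\tau/m\le CK^2|i|^{-1/4}\le1/2$, it gives $\delta_i(t)\le2^{-m}|i|^C\eta\le\eta/4$. Using \eqref{delta0} and $\Xi\ge1$, we obtain
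\[
|\Delta_i(t)|\le|i|^Ce^{-\tau}X\omega(t)+\eta/4\le X\omega(t)/2 .
\]

Next consider the sites $|i|<C_1K^8$ and the variables $(\xi,v)$. On $[t,t+1]$, their equations have Lipschitz constant at most $M=C_2K^{C_2}$ within distance $1$ of $x$, where $C_2\ge1$ does not depend on $C_0$. Let $\tau=(4M)^{-1}$. If $C_0$ is large, then $\Xi(x(s))\ge8M$ on $[t,t+\tau]$, and so $\omega(t+\tau)\le\omega(t)/4$. Integrating over $[t,t+\tau]$ bounds each of these coordinates of $\Delta(t)$ by
\[
X\omega(t+\tau)+\tau M\eta+\delta\omega(t)\le(X/2+\delta)\,\omega(t).
\]
Together, the two cases give $X\le X/2+\delta$.
\end{proof}

\section{Lax Matrices With One Large Eigenvalue}\label{Block}

From now on, fix an integer $\ell\ge20$ and set $n=k+\ell$. The parameter $\Lambda$ tends to $\infty$. Error terms may depend on $n$ and on fixed compact sets, but are otherwise uniform.

Let $\bm L$ be a Jacobi matrix indexed by $[-n,n]$, with largest eigenvalue $\lambda$. Write its spectral measure at the site $-n$ as
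\[
(1+e^{-s})^{-1}(\bar\gamma+e^{-s}\delta_\lambda),
\]
where $\bar\gamma$ is a probability measure with $2n$ atoms. Let $\bar{\bm L}$ be the Jacobi matrix indexed by $[-n,n-1]$ whose spectral measure at $-n$ is $\bar\gamma$. We view $\bar{\bm L}$ as the background on which a quasiparticle $\lambda$ moves, and $s/(2\log\lambda)$ as the approximate distance from $-n$ to that quasiparticle. Define $(\bar{\bm L}',s')$ in the same way from the site $n$. We identify both $\bar{\bm L}$ and $\bar{\bm L}'$ with $2n\times2n$ matrices, keeping the order of the sites.

\begin{lem}\label{density}
We have $\mu_0(d\bm L)\le c_\theta(|\lambda|+\|\bar{\bm L}\|)^{2\theta}e^{-\lambda^2/2}\,\mu_0(d\bar{\bm L})\,d\lambda\,ds$.
\end{lem}

\begin{proof}
In the coordinates $(r,p)$, the density of $\mu_0$ is a constant times $e^{-\Tr\bm L^2/2}\prod a_j^{2\theta}$. The constants for the sizes $2n+1$ and $2n$ have ratio $c_\theta$. By Lemma \ref{classical}(2), the map $\bm L\mapsto(\bar{\bm L},\lambda,s)$ preserves Lebesgue measure. Also $\Tr\bm L^2=\Tr\bar{\bm L}^2+\lambda^2$. Finally, $\prod a_j^2$ is the least squared norm of a monic polynomial of degree $2n$. Testing it with $E-\lambda$ times the monic orthogonal polynomial of $\bar\gamma$ of degree $2n-1$ gives
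\begin{equation}\label{proda}
\prod a_j^2\le(|\lambda|+\|\bar{\bm L}\|)^2\prod\bar a_j^2,
\end{equation}
which completes the proof.
\end{proof}

\begin{lem}\label{shape}
Let $\bar{\bm L}$ lie in a fixed compact set, and let $|\lambda-\Lambda|\le1$ and $s\ge0$. Then,
\begin{equation}\label{center}
\sum_{j=-n}^n(q_j-q_{-n})=s-4n\log\Lambda+O(1).
\end{equation}
If also $\log\Lambda\le s\le(4n-3)\log\Lambda$, then the following hold.
\begin{enumerate}
\item We have $p_{-n}=O(1)$ and $p_n=O(1)$, and $r_j=O(\log\Lambda)$ for $-n\le j<n$.
\item We have $\bar{\bm L}'=\bar{\bm L}+o(1)$ and $s+s'=(4n-2)\log\Lambda+O(1)$. Moreover, $\sum r_j=\sum\bar r_j-2\log\Lambda+o(1)$.
\item If $s\ge(2n+2k+1)\log\Lambda$, then $r_j=\bar r_j+O(\Lambda^{-1})$ for $-n\le j<k$.
\end{enumerate}
\end{lem}

\begin{proof}
The determinant in \eqref{hankel} of order $2n+1$ equals $\prod w_i\prod_{i<j}(\lambda_i-\lambda_j)^2$, which gives \eqref{center}. Each $a_j$ is $O(\Lambda)$, so $r_j\ge-C\log\Lambda$. The left side of \eqref{center} is a positive combination of the $r_j$, so also $r_j\le C\log\Lambda$.

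The weight $w_1$ of $\lambda_1=\lambda$ is at most $e^{-s}\le\Lambda^{-1}$. By Lemma \ref{classical}(1) and \eqref{proda},
\begin{equation}\label{w1}
w_1w_1'=(1+o(1))\Lambda^{-4n}\prod a_j^2\le C\Lambda^{2-4n},
\end{equation}
so $w_1'=O(\Lambda^{-1})$ as well. This bounds $p_{-n}=\sum w_i\lambda_i$ and $p_n=\sum w_i'\lambda_i$, proving (1).

For $i\ge2$, applying Lemma \ref{classical}(1) to both $\bm L$ and $\bar{\bm L}$ gives
\[
w_i'=(1+o(1))\,\bar w_i'\cdot\Lambda^{-2}\prod a_j^2\Big/\prod\bar a_j^2,
\]
where $\bar w_i'$ is the weight of $\lambda_i$ at the last site of $\bar{\bm L}$. Summing over $i\ge2$ shows that $\prod a_j^2=(1+o(1))\Lambda^2\prod\bar a_j^2$, and hence that $w_i'=\bar w_i'+o(1)$. With \eqref{w1}, this proves (2).

In (3), the moments of order at most $2n+2k$ of the spectral measures of $\bm L$ and $\bar{\bm L}$ differ by $O(\Lambda^{-1})$. These moments smoothly determine $r_{-n},\ldots,r_{k-1}$.
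\end{proof}

For a state $z$, let $\lambda(z)$, $s(z)$, and $\bar{\bm L}(z)$ be these coordinates of $\bm L_{[-n,n]}(z)$. Further set
\begin{gather*}
\B(z)=\big(\bar{\bm L}(z),\,Q-q_{-n},\,v\big);\qquad \B_0(x)=\big(\bm L_{[-n,n-1]}(x),\,Q-q_{-n},\,v\big);\\
\alpha(z)=\frac{\lambda(z)^2-\Lambda^2}{2}+U(z);\qquad \kappa=c_\theta\Lambda^{2\theta-1}e^{-\Lambda^2/2}\log\Lambda .
\end{gather*}
Here $Q-q_{-n}$ denotes the vector $(Q_i-q_{-n})$. The number $\kappa$ is the order of the probability of finding a quasiparticle with $\alpha(z)\in[0,1]$ at a given site.

\section{Wave Operators for Fast Quasiparticles}\label{Wave}

\subsection{Incoming and Outgoing Couplings}

Fix $R\ge1$. Let $G$ be the set of states with $|\xi|\le R\log\Lambda$, for which $|v|$, the $|p_j|$ with $|j|\le n$, and the $|r_j|$ with $-n-1\le j\le n$ are all at most $R$. Within distance $1$ of $G$, both $U$ and its gradient are $O((\log\Lambda)^C)$. On $\mathcal E=G\times[0,1]^2$, define the measure
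\[
\nu(dx,d\alpha,d\varsigma)=\kappa\,\m(dx)\,e^{-\alpha}d\alpha\,d\varsigma .
\]
Also set $s_+=2n+2k+12$ and $s_-=2n-2k-15$. We construct the wave operators as couplings between a state $x$ and a state $z$ with one more quasiparticle. This quasiparticle is to the right of the impurity under $\pi^+$, and to its left under $\pi^-$.

\begin{prop}\label{wave}
For large $\Lambda$, there are measures $\pi^+$ and $\pi^-$ on the set of $(x,\alpha,\varsigma;z)\in\mathcal E\times\mathcal X$ with the following properties.
\begin{enumerate}
\item Their marginals on $\mathcal E$ are at most $\nu$, and have mass $\nu(\mathcal E)-o(\kappa)$. Their marginals on $\mathcal X$ are at most $(1+o(1))\mu$.
\item Each $\Pi$-measurable function $g$ satisfies $g(z)=g(x)$, $\pi^\pm$-almost everywhere.
\item Almost everywhere, $\lambda(z)=\Lambda+o(1)$; $\alpha(z)=\alpha+o(1)$; and $s(z)=(s_\pm+\varsigma+o(1))\log\Lambda$. Moreover,
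\[
\B(z)=\B_0(x)+o(1)\ \ \text{under $\pi^+$};\qquad \B(z)=\B_0(S_{2\log\Lambda}\Theta x)+o(1)\ \ \text{under $\pi^-$}.
\]
\end{enumerate}
\end{prop}

It suffices to construct $\pi^+$. Indeed, consider the substitution $(q_j,Q,t)\mapsto(-q_{-j},-Q,-t)$. It sends our system to another one satisfying Assumption \ref{assume}. It reverses the order of the sites in the Lax matrix, and it preserves $G$ and the Pinsker $\sigma$-algebra. So the measure $\pi^+$ for the new system gives a measure for ours that satisfies (1), (2), and the first two claims of (3). Under it, $s'(z)=(s_++\varsigma+o(1))\log\Lambda$, and
\[
\big(\bar{\bm L}',\,Q-q_n,\,v\big)(z)=\big(\bm L_{[1-n,n]},\,Q-q_n,\,v\big)(x)+o(1).
\]
Apply Lemma \ref{shape}(2) with the two ends exchanged. It gives $\bar{\bm L}(z)=\bm L_{[1-n,n]}(x)+o(1)$ and $s(z)=(s_-+1-\varsigma+o(1))\log\Lambda$. It also gives $(Q-q_{-n})(z)=(Q-q_{1-n})(x)-2\log\Lambda+o(1)$. Replacing $\varsigma$ by $1-\varsigma$ yields $\pi^-$.

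\emph{For the rest of this section we lower all labels by $k$.} Thus $U$ involves only particles $j\le0$, and the block $[-n,n]$ becomes $I=[-n-k,\ell]$. Under $\mu$, the measure $\gamma$ of the half-line $j\ge1$ has the law in Lemma \ref{gamma}, and is independent of the remaining coordinates. We abbreviate $\bm A=\bm A_0$. To $(x,\alpha,\varsigma)\in\mathcal E$ we associate
\[
\lambda=\big(\Lambda^2+2\alpha-2U(x)\big)^{1/2}=\Lambda+o(1);\qquad \sigma=(10+\varsigma)\log\Lambda;\qquad \epsilon=e^{-\sigma/2}\le\Lambda^{-5}.
\]
By \eqref{rho}, in these variables
\begin{equation}\label{nu}
\nu=(1+o(1))\,\mu(dx)\,\theta\rho(\lambda)d\lambda\,d\sigma .
\end{equation}

\subsection{Decay of the Quasiparticle Tail}

Let $\mathcal N_\lambda$ be the set of states for which the recurrence at $\lambda$ has no nonzero $\ell^2$ solution $(\psi_j)_{j\ge0}$ with $|\psi_1|\le\lambda^{-1/2}|\psi_0|$. Fix $T\ge1$; all estimates below are uniform in $T$. Write $x(t)=\Phi_tx$. We call a triple in $\mathcal E$ \emph{good} if $x(0),x(T)\notin\mathcal N_\lambda$, and for all $t\ge0$,
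\begin{equation}\label{good}
\int_0^t\Xi(x(s))\,ds\le\frac{\lambda t}{100};\qquad \int_0^t\mathbf 1_{\mathcal N_\lambda}(x(s))\,ds\le\frac{t}{100}.
\end{equation}
We take $C_0$ large enough that a good triple has $K(x)\le\lambda^{1/4}$ and that, along $x(t)$,
\begin{equation}\label{coeff}
|p_0|+|p_1|+a_0\le\min\{\Xi(x(t)),\,\lambda^{1/2}e^t\},\qquad\text{for all $t\ge0$}.
\end{equation}

\begin{lem}\label{most}
The triples that are not good have $\nu$-measure $o(\kappa)$.
\end{lem}

\begin{proof}
Suppose that $\int(\lambda-E)^{-2}\gamma(dE)\le\lambda^{-1}$. Then $\psi_0=1$ and $\psi_j=\int P_{j-1}(E)(\lambda-E)^{-1}\gamma(dE)$ solve the recurrence, and Bessel's inequality gives $\sum_{j\ge1}\psi_j^2\le\lambda^{-1}$. So such a state is not in $\mathcal N_\lambda$.

The range $E\le\lambda/2$ contributes at most $4a_0^2\lambda^{-2}$ to the integral. This exceeds $(2\lambda)^{-1}$ with probability at most $e^{-c\lambda}$. If $X$ is the remaining contribution, then Lemma \ref{gamma} and \eqref{rho} give
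\[
\mu(2\lambda X>1)\le2\,\mathbb E[1-e^{-2\lambda X}]\le2\theta\int_{\lambda/2}^\infty\log\Big(1+\frac{2\lambda}{(\lambda-E)^2}\Big)\rho(E)\,dE\le e^{-c\lambda^2}.
\]
Thus $\mu(\mathcal N_\lambda)\le e^{-c\lambda}$.

The maximal ergodic inequality states that $\mu(\sup_{t>0}t^{-1}\int_0^tf\circ\Phi_s\,ds>A)\le A^{-1}\|f\|_1$. Apply it to $f=\mathbf 1_{\mathcal N_\lambda}$ and to $f=\Xi\mathbf 1_{\Xi>\lambda/200}$, using Lemma \ref{Ktail}. It follows that, for each $\lambda\in[\Lambda-1,\Lambda+1]$, the states violating one of our conditions have $\mu$-measure at most $e^{-\Lambda^c}$. This suffices, since $\m\le e^{(\log\Lambda)^C}\mu$ on $G$ and $d\alpha=\lambda\,d\lambda$.
\end{proof}

Fix a good triple. Let $\psi$ be the $\ell^2$ Lax solution along $x(t)$, and normalize $\Psi=(\psi_0,\psi_1)$ by $|\Psi(0)|=1$. Let $\varphi^0=(\varphi^0_0,\varphi^0_1)$ solve $\partial_t\varphi^0=\bm A(x(t))\varphi^0$, with $\varphi^0(T)=(0,b)$. Here $b>0$ is chosen so that $W=\det(\Psi,\varphi^0)$ satisfies $|W(0)|=\epsilon$, which is possible because $\psi_0(T)\ne0$.

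\begin{lem}\label{linear}
There is a constant $C_3$ such that $|\varphi^0(t)|\le C_3\epsilon e^{-0.4\lambda t}$ on $[0,T]$. Moreover, $\varphi^0_0(0)=o(\epsilon)$ and $|\varphi^0_1(0)|=(1+o(1))\epsilon$.
\end{lem}

\begin{proof}
By \eqref{lax}, we have $\partial_t\log|\Psi|=((\lambda-p_0)\psi_0^2-(\lambda-p_1)\psi_1^2)/(2|\Psi|^2)$. This lies between $\lambda/2-1-\lambda\mathbf 1_{\mathcal N_\lambda}-\Xi$ and $\lambda/2+\Xi$. Also $\partial_tW=\frac12(p_1-p_0)W$. So \eqref{good} gives
\[
e^{0.47\lambda t}\le|\Psi(t)|\le e^{0.51\lambda t};\qquad |W(t)|\le\epsilon e^{0.01\lambda t}.
\]
Write $\varphi^0=X\Psi+W|\Psi|^{-2}\Psi^\perp$, where $\Psi^\perp=(-\psi_1,\psi_0)$ and $X=\langle\varphi^0,\Psi\rangle|\Psi|^{-2}$. Differentiating,
\[
\partial_tX=W|\Psi|^{-4}\big\langle(\bm A+\bm A^{\mathsf T})\Psi^\perp,\Psi\big\rangle,\qquad\text{so}\qquad|\partial_tX|\le C\lambda\epsilon e^{-0.92\lambda t}.
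\]
At time $T$ we have $|\psi_1|\le|\psi_0|$, so $|X|\le|W||\Psi|^{-2}$ there. Hence $|X(t)|\le C\epsilon e^{-0.92\lambda t}$ on $[0,T]$, which gives the first claim.

Integrating the first row of \eqref{lax} backward from $\varphi_0^0(T)=0$, and using \eqref{coeff}, we find
\[
|\varphi_0^0(0)|\le\int_0^Te^{-0.49\lambda t}a_0|\varphi_1^0|\,dt\le C\lambda^{-1/2}\epsilon .
\]
The last claim now follows from $|W(0)|=\epsilon$ and $|\psi_0(0)|=1+o(1)$.
\end{proof}

We now add the quasiparticle. Define $w>0$ by $w/(a_0(x(T))^2+w)=b^2$. By Lemma \ref{linear} and \eqref{coeff}, we have $w=o(1)$. For fixed $(x,\lambda)$, the number $b^2$ is proportional to $e^{-\sigma}$, so $|d\sigma|\le|dw|/w$. By \eqref{nu}, the injective map $(x,\alpha,\varsigma)\mapsto(x(T),\lambda,w)$ therefore sends $\nu$, restricted to the good triples, to a measure bounded by
\begin{equation}\label{campbell}
(1+o(1))\,\mu(dx)\cdot\theta\rho(\lambda)d\lambda\cdot w^{-1}e^{-w}dw .
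\end{equation}
Let $z(T)$ be the state obtained from $x(T)$ by replacing $\gamma$ with $\gamma+w\delta_\lambda$. By Lemma \ref{gamma} and the Mecke formula \cite[Theorem 4.1]{LP}, adding an atom turns the product measure in \eqref{campbell} into $\mu(dz)$ times the counting measure on the atoms of $\gamma(z)$. Hence, after discarding a null set of triples, $z(T)$ lies on a tempered trajectory $z(t)=\Phi_{t-T}z(T)$, and $\lambda$ is not an atom of $\gamma(x(T))$.

Let $\phi$ be the Lax solution along $z(t)$ for which $\varphi=(\phi_0,\phi_1)$ equals $(0,b)$ at time $T$. By the choice of $w$, the sequence $(\phi_j(T))_{j\ge1}$ is the unit eigenvector associated with the new atom. Let $y(t)$ be obtained from $z(t)$ and $\phi$ as in Lemma \ref{remove}. Applying Lemma \ref{atom} to remove the atom from $z(T)$, in which case $c_m=\dd_m$, shows that $y(T)=x(T)$. We set $y=x$ after time $T$.

\begin{lem}\label{nonlinear}
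For $t\in[0,T]$, we have $\|\bm A(z(t))-\bm A(x(t))\|\le1$ and $\dd_0(t)=1+o(1)$, as well as
\[
\|y(t)-x(t)\|\le\Lambda^{-7}e^{-\lambda t/2};\qquad |\varphi(t)-\varphi^0(t)|\le\Lambda^{-7}\epsilon e^{-\lambda t/2}.
\]
\end{lem}

\begin{proof}
Suppose that on an interval $[t_0,T]$ we have
\begin{equation}\label{boot}
|\varphi(t)|\le2C_3\epsilon e^{-0.4\lambda t};\qquad\|\bm A(z(t))-\bm A(x(t))\|\le1 .
\end{equation}
Both bounds hold strictly at $t=T$, where $a_0(z)^2=a_0(x)^2+w$ and $p_1(z)=(1-b^2)p_1(x)+b^2\lambda$. By continuity, it suffices to deduce the lemma on $[t_0,T]$, together with strict forms of \eqref{boot}.

By \eqref{flux}, \eqref{coeff}, and \eqref{boot}, we have $\dd_0=1+O(\epsilon^2)$. The forces in Lemma \ref{remove} are thus at most $\lambda^2\epsilon^2e^{-0.7\lambda t}$. Apply Proposition \ref{stable} with $\mathfrak c=\lambda/2$ and $\delta=\lambda^2\epsilon^2$; this is allowed, as $\omega(t)\ge e^{-0.51\lambda t}$ by \eqref{good}. It gives
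\[
\|y(t)-x(t)\|\le2\lambda^2\epsilon^2e^{-\lambda t/2}.
\]
Next, \eqref{tilde} and the identity $J_1=\phi_1((\lambda-p_1)\phi_1-a_0\phi_0)$ give $\|\bm A(z)-\bm A(y)\|\le C\lambda e^t|\varphi|^2$. Combining these bounds,
\[
\|\bm A(z(t))-\bm A(x(t))\|\le\lambda^3\epsilon^2e^{-0.4\lambda t}.
\]
By \eqref{good} and \eqref{coeff}, the propagator of $\bm A(x(\cdot))$ from time $s$ to time $t\in[0,s]$ has norm at most $e^{\lambda(s-t)/2+0.01\lambda s}$. So Duhamel's formula yields
\[
|\varphi(t)-\varphi^0(t)|\le2C_3\lambda^3\epsilon^3\int_t^Te^{\lambda(s-t)/2-0.79\lambda s}ds\le C\lambda^2\epsilon^3e^{-\lambda t/2}.
\]
Since $\epsilon^2\le\Lambda^{-10}$, these estimates give what was required.
\end{proof}

\subsection{The State at Time Zero}

\begin{lem}\label{zero}
The state $z=z(0)$ satisfies the estimates in Proposition \ref{wave}(3) for $\pi^+$. Moreover, $\dd_{\ell-2}(0)=o(1)$.
\end{lem}

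\begin{proof}
All quantities are taken at time $0$. By Lemmas \ref{linear} and \ref{nonlinear}, we have $\phi_1^2=(1+o(1))e^{-\sigma}$ and $\phi_0/\phi_1=o(1)$. Form $z'$ from $z$ by adding $a_0\phi_0/\phi_1=o(1)$ to $p_1$. Then $(\phi_j)_{j\ge1}$ is an eigenvector of $\bm L_{[1,\infty)}(z')$. So $\gamma(z')$ has an atom at $\lambda$, of mass $w'=a_0^2\phi_1^2/\dd_0\asymp e^{-\sigma}$. Let $y'$ be the state obtained by removing it. By Lemma \ref{atom} and \eqref{tilde}, it differs from $y$ only in $p_1$, and only by $o(1)$. Hence $\|y'-x\|=o(1)$.

Now apply Lemma \ref{atom} in the other direction, to recover $z'$ from $y'$. Below, $a_j$, $p_j$, $u_j$, and $c_j$ refer to $y'$; note that $c_j=\dd_0/\dd_j$. Since $x\in G$, the recurrence gives $a_ju_{j+1}=(\lambda-p_j+O(\Lambda^{-1}))u_j$ for $1\le j\le\ell$. As $\ell\ge20$, it follows that
\begin{equation}\label{cm}
c_m=w'u_m^2\big(1+O(\Lambda^{-2})\big)\asymp e^{-\sigma}\Lambda^{2m-2},\qquad\text{for $\ell-2\le m\le\ell$}.
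\end{equation}
In particular, $\dd_{\ell-2}=o(1)$. Lemma \ref{atom} further gives $p_1(z')=p_1+o(1)$, and
\begin{equation}\label{ends}
a_{\ell-1}(z')^2=a_{\ell-1}^2\frac{c_{\ell-2}c_\ell}{c_{\ell-1}^2}=a_{\ell-2}^2+o(1);\qquad p_\ell(z')=p_{\ell-1}+o(1).
\end{equation}

The estimates \eqref{ends} use only the recurrence and the first equality in \eqref{cm}. So they remain uniform if the entry $a_{\ell-1}$ of $y'$ is decreased to $0$. Doing so changes no other entry of $\bm L_I(z')$. Hence $\bm L_I(z')$ tends to a matrix $\hat{\bm L}$, which differs from $\bm L_I(z)$ in at most three entries and their transposes. These entries are bounded, and they differ by $o(1)$.

The part of $\hat{\bm L}$ on $[1,\ell]$ has the measure $\gamma_{\ell-1}+w'\delta_\lambda$, where $\gamma_{\ell-1}$ is the measure of $y'$ truncated to $[1,\ell-1]$. Indeed, the moments of $\gamma(y')$ tend to those of $\gamma_{\ell-1}$ in the above limit. Writing $\bm L^x=\bm L_{[-n-k,\ell-1]}(x)$, we deduce that
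\begin{equation}\label{traces}
\Tr\bm L_I(z)=\lambda+O(1);\qquad\Tr\bm L_I(z)^2=\Tr(\bm L^x)^2+\lambda^2+o(1).
\end{equation}
The atom $w'\delta_\lambda$ contributes $o(1)$ to the Stieltjes transform at any fixed nonreal point. So, by the Schur complement formula, the first diagonal entries of the resolvents of $\hat{\bm L}$ and $\bm L^x$ differ by $o(1)$ there. The same then holds with $\bm L_I(z)$ in place of $\hat{\bm L}$. Thus the spectral measures of $\bm L_I(z)$ and $\bm L^x$ at the first site are weakly within $o(1)$ of each other.

The matrix $\bm L^x$ ranges over a compact set. Hence $\bm L_I(z)$ has an eigenvalue within $o(1)$ of each of its $2n$ eigenvalues. By \eqref{traces}, the one remaining eigenvalue is positive, with square $\lambda^2+o(1)$. It follows that $\bar{\bm L}(z)=\bm L^x+o(1)$, that $s(z)\ge0$, and that $\lambda(z)^2=\lambda^2+o(1)$.

The states $z$ and $y$ agree on the particles $j\le0$ and on the added particles. So Lemma \ref{nonlinear} gives $\B(z)=\B_0(x)+o(1)$ and $U(z)=U(x)+o(1)$, whence $\alpha(z)=\alpha+o(1)$. Finally, by Lemma \ref{atom}, the left side of \eqref{center} equals $-\log c_\ell+O(1)$. With \eqref{cm}, this gives
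\[
s(z)=\sigma+(4n-2\ell+2)\log\Lambda+O(1)=(s_++\varsigma)\log\Lambda+O(1).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{wave}}

We first show that the map from good triples to $z$ is injective. The state $z$ and the number $\lambda$ determine $x(T)$ and $w$, and hence the triple. So two distinct triples with the same $z$ have $\lambda\ne\lambda'$, and their Lax solutions $\phi$ and $\phi'$ are orthogonal at time $T$. By \eqref{flux} and \eqref{boot}, they satisfy $\sum_{j\ge1}\phi_j\phi_j'=o(1)$ at time $0$.

On the other hand, restrict $\phi(0)$ to $[1,\ell]$ and extend it by zero to $I$. Since $\dd_0=1+o(1)$ and $\dd_{\ell-2}=o(1)$, this vector has norm $1+o(1)$. Its image under $\bm L_I(z)-\lambda$ has norm at most $a_0(|\phi_0|+|\phi_1|)+|a_\ell\phi_{\ell+1}|$. This is $o(\Lambda)$, by the recurrence at the site $\ell$. All but one of the eigenvalues of $\bm L_I(z)$ are bounded, so the vector is within $o(1)$ of the top unit eigenvector, up to sign. The same holds for $\phi'$, which is a contradiction.

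Let $\pi_T$ be the image of $\nu$, restricted to the good triples, under $(x,\alpha,\varsigma)\mapsto(x,\alpha,\varsigma;z)$. By injectivity, at most one atom of each $z(T)$ is counted in the Mecke formula. So \eqref{campbell} and the invariance of $\mu$ show that the marginal of $z$ is at most $(1+o(1))\mu$. Together with Lemmas \ref{most} and \ref{zero}, this proves (1) and (3) for $\pi_T$, uniformly in $T$. Moreover, Lemma \ref{nonlinear} gives
\begin{equation}\label{asym}
|\mathsf o(\Phi_tz)-\mathsf o(\Phi_tx)|\le e^{-t},\qquad\text{for $t\in[0,T]$}.
\end{equation}

Keep $\Lambda$ fixed. By (1), the measures $\pi_T$ are tight; let $\pi^+$ be a weak limit point as $T\to\infty$. Properties (1) and (3) pass to the limit, the latter because it consists of bounds on continuous functions. So does \eqref{asym}, for each fixed $t$. Indeed, by Lusin's theorem, $\mathsf o\circ\Phi_t$ agrees with a continuous function outside a set of arbitrarily small $\mu$-measure, and the marginals of $x$ and $z$ are bounded by a fixed multiple of $\mu$. Lemma \ref{hopf} now gives (2). \qed

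\section{Proof of the Kolmogorov Property}\label{Proof}

We return to the original labels. Let $\mathcal D$ be the set of functions $g=\int\varrho(t)\,g_0\circ\Phi_t\,dt$, where $g_0$ is bounded and $\Pi$-measurable, and $\varrho\in C_c^\infty(\R)$. These functions are $\Pi$-measurable and dense in $L^2(\Pi)$, and they satisfy $\|g\circ\Phi_t-g\|_\infty=O(|t|)$. The following proposition is shown in Section \ref{Cross}.

\begin{prop}\label{cross}
Let $g\in\mathcal D$ and $f\in L^1(\m)$, and let $D=D(\Lambda)$ be $O(\log\Lambda)$. Then,
\[
\lim_{\Lambda\to\infty}\int g\cdot\big(f\circ S_D-f\circ S_{D+2\log\Lambda}\circ\Theta\big)\,d\m=0 .
\]
\end{prop}

\subsection{Proofs of the Results From Section \ref{Results}}

\begin{proof}[Proof of Theorem \ref{main1}]
Fix $g\in\mathcal D$, $f\in L^1(\m)$, and $u\in\R$. Set $I_j(D)=\int g\cdot f\circ S_D\circ\Theta^j\,d\m$. Proposition \ref{cross}, applied to $f$ and then to $f\circ\Theta$, gives
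\[
I_0(0)=I_1(2\log\Lambda)+o(1)=I_2(4\log\Lambda)+o(1).
\]
Applied to $f\circ\Theta$ with $\Lambda^2e^{-u/2}$ in place of $\Lambda$, it gives $I_1(u)=I_2(4\log\Lambda)+o(1)$. Hence $I_0(0)=I_1(u)$ for all $u$ and $f$. So $g$ is invariant under $\Theta$ and under every $S_u$.

By the latter invariance, $g$ is a function of $(r,p)$, $(Q_i-Q_1)$, and $v$. In these variables, $\Theta$ shifts $(r,p)$ and fixes the rest. The shift is ergodic under the product measure $\mu_0$, so $g$ does not depend on $(r,p)$. The theorem follows, since $\mathcal D$ is dense in $L^2(\Pi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
If $g\in\mathcal D$, then its time derivative $\dot g$ also lies in $\mathcal D$. By Theorem \ref{main1}, we may regard both as functions of $(Q,v)$. Let $f$ be a smooth, compactly supported function of $\mathsf o$. Invariance of $\mu$ gives $\int\dot gf\,d\mu=-\int g\dot f\,d\mu$. Integrating out $a_k^2$ and $a_{-k-1}^2$ replaces them by $\theta$, and so replaces $\dot f$ by the derivative of $f$ along $\Phi^k$. That flow preserves the law of $\mathsf o$, which has a smooth positive density. Therefore $Y_qg=\dot g$, as distributions in $(q,Q,v)$. The coefficients of $Y_q$ are smooth in $q$, so this holds for each fixed $q$.

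Consider the smooth vector fields $X$ such that $Xg=0$, as a distribution, for all $g\in\mathcal D$. They form a Lie algebra that is closed under multiplication by smooth functions and contains every $Y_q-Y_{q'}$. It is also closed under brackets with $Y_q$, because $[X,Y_q]g=X\dot g-Y_qXg=0$. So it contains $\mathfrak g$. By the bracket condition, each $g\in\mathcal D$ has zero gradient on a connected open set of full measure. Thus $g$ is constant, and $\Pi$ is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{return}]
The first part follows from mixing, upon approximating $d\mu'/d\mu$ in $L^1(\mu)$ by bounded functions. For the second, assume that $\int fd\mu=0$. The infinite time average under $\Phi^N$ is an orthogonal projection of $T^{-1}\int_0^Tf\circ\Phi_t^Ndt$, for any $T$. By Proposition \ref{flow}, the norm of the latter tends to $\|T^{-1}\int_0^Tf\circ\Phi_t\,dt\|_2$ as $N\to\infty$. By ergodicity, this tends to $0$ as $T\to\infty$.
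\end{proof}

\subsection{Crossing the Impurity}\label{Cross}

We now prove Proposition \ref{cross}. The maps $S_D$ and $\Theta$ preserve $\m$, and $n$ may be taken as large as we like. So, by density and linearity, we may assume that $f=h\circ\B_0$, where $h\ge0$ is continuous and compactly supported. Define the translate $h_D$ of $h$ by $h_D\circ\B_0=f\circ S_D$. For bounded $g$, set
\[
A^+(g)=\int g\cdot f\circ S_D\,d\m;\qquad A^-(g)=\int g\cdot f\circ S_{D+2\log\Lambda}\circ\Theta\,d\m .
\]
Fix a continuous function $\chi\ge0$, supported in $(0,1)$, with $\int\chi(\alpha)e^{-\alpha}d\alpha\cdot\int\chi(\varsigma)d\varsigma=1$. The function
\[
H(z)=h_D(\B(z))\cdot\chi(\alpha(z))\cdot\chi\Big(\frac{s(z)}{\log\Lambda}-s_+\Big)\cdot\mathbf 1_{|\lambda(z)-\Lambda|\le1}
\]
detects a fast quasiparticle just to the right of the impurity. The next lemma states that either coupling accounts for almost all such states.

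\begin{lem}\label{three}
We have $\kappa^{-1}\int Hd\mu\le\int fd\m+o(1)$. Moreover, suppose that $g$ is $\Pi$-measurable, that $0\le g\le1$, and that $\|g\circ\Phi_t-g\|_\infty=O(|t|)$. Then $\kappa^{-1}\int gHd\mu\ge A^\pm(g)-o(1)$, for both choices of sign.
\end{lem}

\begin{proof}[Proof of Proposition \ref{cross}]
Since $A^\pm(1)=\int fd\m$, we may assume after an affine change that $0\le g\le1$. Applying Lemma \ref{three} to $g$ and to $1-g$, we find
\[
A^-(g)+A^+(1-g)\le\kappa^{-1}\int Hd\mu+o(1)\le A^+(1)+o(1).
\]
So $A^-(g)\le A^+(g)+o(1)$. Exchanging the two signs gives the reverse bound.
\end{proof}

To prove Lemma \ref{three}, we follow the quasiparticle across the impurity. This takes time $t_*=(s_+-s_-)\Lambda^{-1}\log\Lambda$.

\begin{lem}\label{transport}
There is a set of $\mu$-measure $o(\kappa)$ such that the following holds for $z$ outside of it. Suppose that $z$ satisfies Proposition \ref{wave}(3) for $\pi^-$, and that $\B(z)$ is within $o(1)$ of the support of $h_D$. Then, between times $0$ and $t_*$, the quantities $\B$, $\lambda$, and $\alpha$ change by $o(1)$, and $s$ increases by $(s_+-s_-)\log\Lambda+O(1)$.
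\end{lem}

\begin{proof}
Let $\mathcal Z$ be the set of states for which $\B$ is within distance $1$ of the support of $h_D$, and
\[
|\lambda-\Lambda|\le1;\qquad|\alpha|\le2;\qquad\log\Lambda\le s\le(4n-3)\log\Lambda .
\]
On $\mathcal Z$, Lemma \ref{shape}(1) shows that $U$ and its gradient are $O((\log\Lambda)^C)$. Hence $|\lambda-\Lambda|\le\Lambda^{-1}(\log\Lambda)^C$ there. Also $e^{-\lambda^2/2-U}\le e^{2-\Lambda^2/2}$ on $\mathcal Z$, so Lemma \ref{density} gives $\mu(\mathcal Z)\le\kappa(\log\Lambda)^C$.

The event $\mathcal Z$ is independent of $a_n$ and $a_{-n-1}$. By stationarity, the impulse
\[
\mathcal I(z)=\int_0^{t_*}\big(\mathbf 1_{\mathcal Z}\cdot(a_n^2+a_{-n-1}^2)\big)(\Phi_tz)\,dt
\]
therefore has mean $2\theta t_*\mu(\mathcal Z)$. By Markov's inequality, $\mathcal I\le\Lambda^{-1/2}$ outside a set of measure $o(\kappa)$.

Take $z$ outside this set. We establish the estimates up to the smaller of $t_*$ and the exit time from $\mathcal Z$. Since $1<s_-$ and $s_++1<4n-3$, they also show that this exit time exceeds $t_*$.

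The matrix $\bm L=\bm L_{[-n,n]}$ satisfies $\partial_t\bm L=[\bm M,\bm L]+\bm F$. Here $\bm M$ is skew-symmetric and tridiagonal, with $M_{j+1,j}=a_j/2$. The matrix $\bm F$ is diagonal, and consists of the forces $F_j$ and the two boundary forces $a_{-n-1}^2$ and $-a_n^2$. By the bounds above, $\int\|\bm F\|dt=o(1)$. So all eigenvalues change by $o(1)$.

The eigenvalues are separated by a fixed distance. By first order perturbation theory, the first entry $u_i$ of the $i$-th unit eigenvector thus satisfies
\[
\partial_tu_i=-\tfrac12(\lambda_i-p_{-n})u_i+O(\|\bm F\|).
\]
For $i\ge2$, the right side is $O(1+\|\bm F\|)$, so $\bar{\bm L}$ changes by $o(1)$. The same is true of $v$ and $Q-q_{-n}$, whose derivatives are $O((\log\Lambda)^C)$. This gives the claim for $\B$.

The energy $\frac12\lambda^2+\frac12\Tr\bar{\bm L}^2+\frac12\sum m_iv_i^2+U$ of the block has derivative $a_{-n-1}^2p_{-n}-a_n^2p_n$. Since $p_{\pm n}=O(1)$, it changes by $o(1)$, and hence so does $\alpha$. Finally, the left side of \eqref{center} has derivative $\Tr\bm L-(2n+1)p_{-n}=\Lambda+O(1)$. So $s$ increases by $\Lambda t+O(1)$ in time $t$.
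\end{proof}

\begin{proof}[Proof of Lemma \ref{three}]
Define $\bar U$ by $U=\bar U\circ\B_0$. On the support of $H$, Lemma \ref{shape}(3) gives $U(z)=\bar U(\B(z))+o(1)$. Apply Lemma \ref{density}, and then, for fixed $\B$, change variables from $(\lambda,s)$ to $\alpha=(\lambda^2-\Lambda^2)/2+\bar U(\B)$ and $\varsigma=s/\log\Lambda-s_+$. This gives
\[
\int Hd\mu\le\kappa\int h_D\circ\B_0\,d\m\int\chi(\alpha)e^{-\alpha}d\alpha\int\chi(\varsigma)d\varsigma+o(\kappa),
\]
which is the first claim.

For the second, fix $R$ and apply Proposition \ref{wave}. Set $f^+=f\circ S_D$ and $f^-=f\circ S_{D+2\log\Lambda}\circ\Theta$. Let $\mathcal E^\pm$ be the part of $\mathcal E$ on which $f^\pm(x)>0$; it has $\nu$-measure $O(\kappa)$. Set $t_+=0$ and $t_-=t_*$. We claim that on $\mathcal E^\pm\times\mathcal X$, outside a set of $\pi^\pm$-measure $o(\kappa)$,
\[
(gH)(\Phi_{t_\pm}z)=g(x)f^\pm(x)\chi(\alpha)\chi(\varsigma)+o(1).
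\]
For $\pi^+$, this follows from parts (2) and (3) of Proposition \ref{wave}. For $\pi^-$, we use in addition Lemma \ref{transport} and the bound $\|g\circ\Phi_{t_*}-g\|_\infty=o(1)$. The exceptional set in that lemma has $\pi^-$-measure $o(\kappa)$, by part (1).

By part (1) again and the invariance of $\mu$, we obtain
\[
(1+o(1))\int gHd\mu\ge\int(gH)(\Phi_{t_\pm}z)\,d\pi^\pm\ge\kappa\int_Ggf^\pm d\m-o(\kappa).
\]
Since $D=O(\log\Lambda)$, the integral of $f^\pm$ over the complement of $G$ tends to $0$ as $R\to\infty$, uniformly for large $\Lambda$. Letting $\Lambda$ and then $R$ tend to $\infty$ completes the proof.
\end{proof}

\appendix

\section{Proofs of Results From Section \ref{Prelim}}\label{App}

\begin{proof}[Proofs of Proposition \ref{flow} and Lemma \ref{Ktail}]
Under $\mu$, each of $|p_j|$, $a_j$, $|r_j|$, $|\xi|$, and $|v|$ has an exponential moment, uniformly in $j$. For $X=a_j$ or $X=|r_j|$ at the impurity, this follows by splitting according to whether $|\xi|\ge X$, and using both bounds on $U$ from below in Assumption \ref{assume}.

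The flow $\Phi^N$ preserves Lebesgue measure, and also its energy plus $\theta(q_N-q_{-N})$. The latter quantity bounds the velocities. So $\Phi^N$ is global and preserves $\mu$. Define $K^N$ by \eqref{K}, with $\Phi^N$ in place of $\Phi$. On a unit time interval, the numerator in \eqref{K} is at most its initial value plus the integral of the absolute value of its derivative. By stationarity, its supremum there has $L^m$ norm at most $(Cm)^C$. Summing $m$-th powers over all sites and unit intervals gives $\|K^N\|_m\le(Cm)^C$ for $m\ge9$, uniformly in $N$.

In particular, almost surely $K^N\le N^{o(1)}$. Apply Lemma \ref{LR} to the difference of $\Phi^Nx$ and $\Phi^{N+1}x$, treating the impurity as a single site, with $M=N^{2/3}$ and $m=\lfloor N/2\rfloor$. For each coordinate and compact time interval, the resulting bounds are summable in $N$. So $\Phi_t^Nx$ converges to a solution $\Phi_tx$, which has law $\mu$ at each time. Since $K\le\liminf K^N$, this solution is tempered, and $\|K\|_m\le(Cm)^C$. This proves Lemma \ref{Ktail}. Uniqueness, and hence the group property, follow from Lemma \ref{LR} with $M=Cm^{1/2}$, upon letting $m\to\infty$.
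\end{proof}

\begin{proof}[Proof of Lemma \ref{atom}]
Let $u=(u_1,\ldots,u_m)^{\mathsf T}$. In the basis $P_0,\ldots,P_{m-1}$, the Gram matrices of $\gamma'(dE)$ and $E\gamma'(dE)$ are $\bm G=1+wuu^{\mathsf T}$ and $\bm G'=\bm L_{[1,m]}+\lambda wuu^{\mathsf T}$. Since $\det\bm G=c_m$, the first identity follows from \eqref{hankel}. The second follows from $\sum_{j\le m}p_j'=\Tr\bm G^{-1}\bm G'$, upon inserting $\bm G^{-1}=1-wuu^{\mathsf T}/c_m$ and $u^{\mathsf T}\bm L_{[1,m]}u=\lambda|u|^2-a_mu_mu_{m+1}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{laxlem}]
Let $\bm T_j$ be the transfer matrix that takes $(\phi_{j-1},\phi_j)$ to $(\phi_j,\phi_{j+1})$. The Toda equations for $a_{j-1}$, $p_j$, and $a_j$ give $\partial_t\bm T_j=\bm A_j\bm T_j-\bm T_j\bm A_{j-1}$. So \eqref{lax} at $j=0$ implies it for all $j\ge0$, which proves the first claim.

From \eqref{lax}, we have $\partial_t\phi_j=\frac12(a_{j-1}\phi_{j-1}-a_j\phi_{j+1})$ for $j\ge1$. Thus $\partial_t\phi_j^2=J_{j-1}-J_j$, where $J_j=a_j\phi_j\phi_{j+1}$. Work on a compact time interval, and suppose that $\phi\in\ell^2$ at some time in it. Set $E_m=\sum_{j=1}^m\phi_j^2$. The recurrence gives $|J_m|\le Cm^{1/4}E_m$ for $m\ge2$, so $E_m\le Ce^{Cm^{1/4}}$ by Gr\"onwall's inequality.

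For $\eta>0$, we may therefore differentiate $E^\eta=\sum_{j\ge1}e^{-\eta\sqrt j}\phi_j^2$ term by term. Summation by parts gives $|\partial_tE^\eta|\le|J_0|+C\eta E^\eta$ for $\eta\le1$. Applying Gr\"onwall's inequality and letting $\eta\to0$ bounds the $\ell^2$ norm at all times. The same summation by parts for $\phi_j\psi_j$, whose error is $O(\eta)$, yields \eqref{flux}.

Finally, for two solutions with the same $\lambda$, the Wronskian $a_j(\phi_j\psi_{j+1}-\phi_{j+1}\psi_j)$ does not depend on $j$. Since $\sum a_j^{-1}=\infty$, it vanishes if both lie in $\ell^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{remove}]
No two consecutive entries of $\phi$ vanish, so $\dd_j>0$. By \eqref{flux}, we have $\partial_t\dd_j=J_j$, and hence $\partial_t\tilde q_j=\tilde p_j$. By \eqref{lax}, we have $\partial_tJ_j=a_j^2(\phi_j^2-\phi_{j+1}^2)$. Therefore, for $j\ge0$,
\[
\partial_t^2\log\dd_j=\hat a_j^2-a_j^2,\qquad\text{where}\quad\hat a_j^2=a_j^2\,\dd_{j-1}\dd_{j+1}\dd_j^{-2}.
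\]
It follows that $\partial_t\tilde p_j=\hat a_{j-1}^2-\hat a_j^2$ for $j\ge1$. Now $\tilde a_j=\hat a_j$ for $j\ge1$, while $\tilde a_0^2=a_0^2\dd_1/\dd_0$. So the additional forces on the particles $0$ and $1$ are
\[
\tilde a_0^2-a_0^2=-a_0^2\phi_1^2/\dd_0,\qquad\text{and}\qquad\hat a_0^2-\tilde a_0^2=\tilde a_0^2\phi_0^2/\dd_0 .
\]
Lastly, the recurrence at $j+1$ gives $a_j^2\phi_j^2/\dd_j\le(\lambda-p_{j+1})^2+a_{j+1}^2$. The left side bounds both $\hat a_j^2-a_j^2$ and $J_j^2/\dd_j^2$ from above, so the new trajectory is tempered.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hopf}]
The functions $\mathsf o\circ\Phi_t$, over $t\in\mathbb Q$, generate the full $\sigma$-algebra. Indeed, the trajectory of $\mathsf o$ determines $a_k^2=a_{k-1}^2+F_k-\dot p_k$, then $p_{k+1}=p_k+\dot r_k$, and so on in both directions.

For each coordinate $\mathsf o_i$, the sum $\sum_{m\ge1}\mu(|\mathsf o_i-u|\le e^{-m})$ is integrable over $u\in\R$. So it is finite for all $u$ in some countable dense set. Build increasing finite partitions $\mathcal P_l$ from the events $\{\mathsf o_i\circ\Phi_t\le u\}$, over such $u$ and over $t\in\mathbb Q$. By the Borel--Cantelli lemma, for $\pi$-almost every $(x,z)$ and each $l$, the states $\Phi_mx$ and $\Phi_mz$ lie in the same part of $\mathcal P_l$ for all large integers $m$. Hence no tail event of $\mathcal P_l$ separates $x$ from $z$. The events that almost everywhere do not separate $x$ from $z$ form a $\sigma$-algebra containing the $\mu$-null sets. By \eqref{tail}, it contains $\Pi$.
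\end{proof}

\end{document}
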